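# The period of higher real K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a Lubin–Tate theory of height $h$ at the prime $p$, and let $G$ be a finite subgroup of the small Morava stabilizer group, of order divisible by $p$. For every odd $p$ we prove that $E^{hG}$ has period $2|G|\,p^{h/(p-1)}$. We prove that this is the least period when $p$ is odd and $p^2\nmid |G|$, and when $p=2$ and the Sylow subgroup is cyclic. Along the way we linearize the action of every finite $p$-subgroup on $\pi_*E$ for odd $p$, and compute the $C_p$-Tate spectral sequence at every height.

## 1. Introduction

Let $F$ be a formal group of height $h$ over a perfect field $k$ of characteristic $p$, and let $E$ be its Lubin–Tate spectrum. Let $G\subset \mathrm{Aut}(k,F)$ be finite, and let $G_0$ be the subgroup acting trivially on $k$. An integer $n$ is a *period* if $\pi_nE^{hG}$ contains a unit. Write $\mathrm{per}(G)$ for the least positive period.

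If $p\nmid|G_0|$, then $\mathrm{per}(G)=2|G_0|$. Assume from now on that $p$ divides $|G_0|$. Then $h=(p-1)f$ for an integer $f$, and we put
$$P(G)=2\,|G_0|\,p^{f}.$$

### Previous results

* For $h=p-1$, the period follows from the calculation of Hopkins and Miller; see [Na].
* For $p=2$, Hahn and Shi [HS] computed $E^{hC_2}$. Duan, Hill, Li, Liu, Shi, Wang and Xu [D+] proved that $P(G)$ is always a period. They record minimality only when the Sylow subgroup is $C_2$ or $h\le4$, and leave it open in general.
* For $p$ odd and $h>p-1$, Hill, Hopkins and Ravenel announced a calculation for $C_p$ [Hi, Ra]. The written sketch assumes a conjecture of Hopkins about the action on $E_*$, and I know of no complete proof. That conjecture was proved for cyclic $2$-groups in [BHSZ], and for $C_9$ at height $6$ in the solution of the $3$-primary Kervaire invariant problem [OAI]. The latter paper explicitly leaves open the conjectured $972$-periodicity of $E_6^{hC_9}$ [BR].

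### New results

**Theorem A.** *If $p$ is odd, then $P(G)$ is a period, for every $h$ and $G$.*

For example, $E_6^{hC_9}$ is $486$-periodic.

**Theorem B.** *We have $\mathrm{per}(G)=P(G)$ in each of the following cases:*

1. *$p$ is odd and $p^2\nmid|G_0|$;*
2. *$p=2$ and the Sylow $2$-subgroup of $G_0$ is cyclic.*

This gives the exact period for every finite $G$ when $p$ is odd and $p(p-1)\nmid h$, and when $p=2$ and $h\not\equiv2 \pmod 4$. I do not prove minimality for $C_{p^n}$ with $p$ odd and $n\ge2$, or for $Q_8$ at heights $h\geq 6$.

The next two theorems establish the predictions of Hill, Hopkins and Ravenel. In both, $p$ is odd and $k=\bar{\mathbb F}_p$.

**Theorem C.** *Let $G=C_{p^n}$ and $f=p^{n-1}m$. Then $E_*$ is $G$-equivariantly isomorphic to a completed localization of the symmetric algebra over $W(k)$ on $W(k)[\zeta_{p^n}]^{\oplus m}$, placed in degree $-2$.*

Put $e_i=p^i-1$.

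**Theorem D.** *The Tate spectral sequence for $C_p$ acting on $E$ has*
$$\hat E_2=k[[\delta_1,\dots,\delta_{f-1}]][v^{\pm1},b^{\pm1}]\otimes\Lambda(\eta_1,\dots,\eta_f).$$
*The bidegrees $(s,t)$ are $|\delta_i|=(0,0)$, $|v|=(2p-2,2p)$, $|b|=(-2,0)$ and $|\eta_i|=(2e_i+1-2p^{i-1},2e_i)$. The subring $k[[\delta]][v^{\pm1}]$ and the $\eta_i$ consist of permanent cycles. All differentials follow multiplicatively from*
$$d_{2e_i+1}\big(b^{p^{i-1}}\big)=\eta_i,\qquad d_{2(p-1)e_i+1}\big(\eta_i\,b^{(p-1)p^{i-1}}\big)=\theta_i\qquad(1\le i\le f).$$
*Here the $\theta_iv^{-e_i}$ with $i<f$ form a regular system of parameters of $k[[\delta]]$, and $\theta_fv^{-e_f}$ is a unit of that ring.*

### Methods

There are three main ideas.

* Residues on the formal group give enough classes with zero transfer to linearize the action (§3). This uses the freeness of the circle Tate construction, a phenomenon studied in [BC].
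* Once $p$ is a transfer, a $p$-th power survives $p$ times as long as the original class (§4). This is a filtered form of the classical arguments of Kudo and Toda. It removes the need for an odd-primary analogue of Real bordism.
* At $p=2$, half the period becomes a period away from the closed point of Lubin–Tate space. The obstruction to extending it is a local cohomology class, and a duality argument shows that this class remains nonzero after taking norms (§7).

## 2. Conventions and reductions

Equivariant spectra are Borel unless called genuine. We write $\pi_V^HX$ for equivariant homotopy classes of maps $S^V\to X$, and $X^Y$ for the function spectrum from $Y_+$. The Euler class of $V$ is $a_V$, and the real regular representation is $\rho_H=1+\bar\rho_H$. Transfers and multiplicative norms are written $\mathrm{tr}$ and $N$. Let $\mathfrak m\subset E_0$ be the maximal ideal and $K_*=E_*/\mathfrak m$.

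A class in $\pi_V^HE$ is a unit exactly when its underlying class is a unit. If such a class exists, we call $V$ a period. Periods form a subgroup of $RO(H)$, and norms show that a representation induced from a period is a period.

**Lemma 2.1.** *Let $H$ be a Sylow $p$-subgroup of $G_0$. Then*
$$\mathrm{per}(G)=\mathrm{per}(G_0)=\mathrm{lcm}\big(\mathrm{per}(H),\,2[G_0:H]\big).$$
*If $H$ is cyclic, then $\mathrm{per}(H)$ depends only on $p$, $h$ and $|H|$.*

*Proof.* Periods restrict to subgroups. If $z$ is a unit for $G_0$, independence of field automorphisms gives $c\in W(k)$ such that $\mathrm{tr}_{G_0}^G(cz)$ is nonzero modulo $\mathfrak m$. This proves the first equality.

The group $G_0$ acts on $K_2$ by a character with kernel $H$. So if $2j$ is a period for $G_0$, then $[G_0:H]$ divides $j$. Conversely, if $[G_0:H]$ divides $j$, the transfer of a unit in $\pi_{2j}^HE$ is a unit.

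For an extension $k'/k$ of perfect fields, $E(k')$ is equivariantly a completed sum of copies of $E(k)$. Some component of a unit is a unit, so the periods do not change. Over an algebraically closed field, $F$ is unique up to isomorphism. By Skolem–Noether, cyclic $p$-subgroups of the same order are then conjugate in $\mathrm{Aut}(k,F)$. ∎

It therefore suffices to prove Theorems A and B for cyclic $p$-groups and a convenient $(k,F)$.

**In §§3–6, $p$ is odd and $k=\bar{\mathbb F}_p$.** Let $C=\langle g\rangle$ have order $p$, and put $q=p^f$.

The centralizer of $C$ in $\mathrm{End}(F)\otimes\mathbb Q$ is a division algebra of index $f$ over $\mathbb Q_p(\zeta_p)$. It contains a cyclic group $\mu$ of order $q-1$, which acts on $K_2$ by a faithful character $\chi$. Put $E'=E^{h\mu}$. Since $\mu$ contains the central $(p-1)$-st roots of unity, $\pi_*E'$ is concentrated in degrees divisible by $2(p-1)$.

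## 3. The coefficient ring

Let the circle $\mathbb T$ act trivially on $E$. Choose a coordinate $x$ on which $\mu$ acts by $\chi$, so that $\pi_0E^{h\mathbb T}=E_0[[x]]$. Put $\mathcal E=L_{K(h)}E^{t\mathbb T}$, with $\pi_0\mathcal E=E_0((x))^\wedge_{\mathfrak m}$.

The natural map $E^{t\mathbb T}\to\Sigma^2E_{h\mathbb T}\to\Sigma^2E$ extends to an equivariant $E$-linear map
$$\mathrm{Res}:\mathcal E\to\Sigma^2E.$$
It is equivariantly null on $E^{h\mathbb T}$, and it sends $x^{-1}$ to a unit in $\pi_{-2}E$.

The endomorphism $g-1$ of $F$ has height $f$. Thus $gx\equiv x+cx^q+\cdots$ modulo $\mathfrak m$, with $c\ne0$. In characteristic $p$ the trace is the operator $(g-1)^{p-1}$, so
$$D:=\mathrm{tr}_e^C(x^{p-1})\equiv(p-1)!\,c^{p-1}x^{(p-1)q}+\cdots\pmod{\mathfrak m}.$$
Hence $D$ is a unit in $\pi_0^C\mathcal E$. Put $y=N_e^C(x)\in\pi_0^CE^{h\mathbb T}$, and define
$$w_i=\mathrm{Res}\big(x^{p-1}\,y^{\,q-p^{i-1}-1}/D\big)\in\pi_{-2}E\qquad(1\le i\le f).$$

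Frobenius reciprocity gives
$$\mathrm{tr}_e^C(w_i)=\mathrm{Res}\big(y^{\,q-p^{i-1}-1}\big)=0\quad\text{in }\pi_{-2}^CE.\tag{3.1}$$
Modulo $\mathfrak m$, the Laurent series defining $w_i$ has order $q-p^i-1$. So $w_f$ is a unit, and $w_i\in\mathfrak mE_{-2}$ for $i<f$. The group $\mu$ acts on $w_i$ by $\chi^{-p^i}$.

**Lemma 3.1.** *Let $\psi:E_*\to K_*[\varepsilon]/\varepsilon^2$ be a graded $W(k)$-algebra map lifting the reduction, with $\psi g=\psi$. Then $\psi(gx-x)$ has order $p^i$ for some $1\le i\le f$. If $i=f$, then $\psi(\mathfrak m)=0$. If $i<f$, then $\psi(w_i)\ne0$.*

*Proof.* The element $g$ induces an automorphism, with derivative $1$, of the formal group over $k[\varepsilon]$. The series $gx-x$ is a unit multiple of the series of the endomorphism $\varpi=g-1$. The lowest term of an endomorphism is additive, so its degree is a power of $p$. This gives the first claim.

Suppose $i=f$. Endomorphisms of a deformation inject into $\mathrm{End}(F)$, so $[p]$ is a unit times $\varpi^{p-1}$. Thus $[p](x)$ has order $p^h$, which means that $\psi(\mathfrak m)=0$.

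Suppose $i<f$. Write the operator $g-1$ on $k[\varepsilon][[x]]$ as $A_0+\varepsilon A_1$. Then
$$A_0x^j=jc\,x^{j+q-1}+\cdots,\qquad A_1x^j=jc'x^{j+p^i-1}+\cdots,\qquad c'\neq0 .$$
Hence $\psi(D)=D_0+\varepsilon D_1$, where $D_0$ has order $(p-1)q$ and
$$D_1=(p-1)\,(p-1)!\,c^{p-2}c'\,x^{(p-2)q+p^i}+\cdots .$$
Now $1/\psi(D)=D_0^{-1}(1-\varepsilon D_1/D_0)$, and $y$ is $x^p$ times a unit. So the series defining $w_i$ maps to a power series plus $\varepsilon$ times a series of order $(q-p^i-1)+(p^i-q)=-1$. Its residue is nonzero. ∎

**Proof of Theorem C.** The vector space $\mathfrak c=E_{-2}/(p,\mathfrak m^2)$ has dimension $h$. Its $C$-invariant linear functionals correspond to the maps $\psi$ of Lemma 3.1, by taking the coefficient of $\varepsilon$.

If such a functional kills every $w_i$, the lemma shows that it kills $\mathfrak mE_{-2}$. Since $w_f$ is a unit, the functional is zero. By Nakayama's lemma, the $w_i$ generate $\mathfrak c$ over $k[C]$. They have trace zero, so the $h$ elements $g^jw_i$ with $0\le j\le p-2$ form a basis.

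Let $G=\langle\gamma\rangle\supset C$, with $g=\gamma^{l}$ and $l=p^{n-1}$. All Jordan blocks of $g-1=(\gamma-1)^l$ on $\mathfrak c$ have size $p-1\geq2$. So all Jordan blocks of $\gamma-1$ have size $l(p-1)$. Thus $\mathfrak c$ is free of rank $m$ over the local ring $k\otimes\mathbb Z[\zeta_{p^n}]$, and a basis can be chosen from among the $w_i$.

These $m$ elements define a $G$-map $W(k)[\zeta_{p^n}]^{\oplus m}\to E_{-2}$ whose reduction is an isomorphism onto $\mathfrak c$. The induced map from the symmetric algebra becomes an isomorphism after inverting the norm of $w_f$ and completing at the preimage of $\mathfrak m$. ∎

### Tate cohomology

Let $\mathbb L=\mathbb Z[C]/(\sum g^j)$. Let $\beta$ generate $H^2(C;\mathbb Z)$, and put $b=\beta^{-1}$.

The module $\mathrm{Sym}^j\mathbb Z[C]$ is free, apart from one trivial summand when $p\mid j$. Also $\mathrm{Sym}^j\mathbb L=\mathrm{Sym}^j\mathbb Z[C]/\mathrm{Sym}^{j-1}\mathbb Z[C]$. Therefore
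$$\hat H^*(C;\mathrm{Sym}\,\mathbb L)=\mathbb F_p[\mathsf n,b^{\pm1}]\otimes\Lambda(\alpha),$$
where $\mathsf n\in\mathrm{Sym}^p\mathbb L$ is the product of the conjugates of the generator, and $\alpha$ generates $\hat H^{-1}(C;\mathbb L)$. In particular,
$$\hat H^{\rm odd}(C;\mathrm{Sym}^p\mathbb L)=0.\tag{3.2}$$

Put $\delta_i=N(w_i/w_f)$ and $v=N(w_f)^{-1}\beta^{p-1}$, and let $\alpha_i\in\hat H^{-1}(C;E_{-2})$ be the class of $w_i$. The Künneth formula for $C$-lattices and flatness of completion over the invariant ring give
$$\hat H^*(C;E_*)=k[[\delta_1,\dots,\delta_{f-1}]][v^{\pm1},b^{\pm1}]\otimes\Lambda(\alpha_1,\dots,\alpha_f).\tag{3.3}$$

## 4. Powers in the Tate spectral sequence

**Lemma 4.1.** *We have $p=[C]$ in $\pi_0^CE$, where $[C]=\mathrm{tr}_e^C(1)$. If $G\supset C$ is a cyclic $p$-group and $G'$ has index $p$ in $G$, then $p\in\pi_0^GE$ is a transfer from $G'$.*

*Proof.* Apply $N=N_e^G$ to the relation $\sum g^jw_f=0$. Translation by $g$ is a complex linear automorphism of $2\rho_G$, so $N(gw_f)=N(w_f)$. The sum formula for norms gives
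$$0=pN(w_f)+\mathrm{tr}_{G'}^G(z)$$
for some $z$. Since $N(w_f)$ is a unit, $p$ is a transfer.

For $G=C$, the sum formula exhibits $z$ as the image of an element $\tilde z\in\mathrm{Sym}^p\mathbb L$ of trace $-p\mathsf n$. By (3.2), $\tilde z+\mathsf n$ lies in the image of $g-1$. So $\mathrm{tr}(z)=-[C]N(w_f)$. ∎

Let $A$ be a $p$-local $\mathbb E_\infty$-ring with an action of $C$. The spectra $T_r=(\tau_{\ge r}A)^{tC}$ form a filtered $\mathbb E_\infty$-ring, with
$$\pi_n\mathrm{gr}^rT=\hat H^{r-n}(C;\pi_rA).$$
The associated spectral sequence is the Tate spectral sequence. If a class in $\mathrm{gr}^0$ lifts to $T_0/T_r$, it survives to $\hat E_{r+1}$, and the boundary of the lift in $\mathrm{gr}^r$ represents its $d_{r+1}$.

Any odd Tate class $\eta$ is a power of $\beta$ times the class in $\hat H^{-1}$ of an element $\tilde\eta$ of trace zero.

**Lemma 4.2.** *Suppose $p=0$ in $\pi_0T_0$. Let $\xi\in\pi_{2n}\mathrm{gr}^0T$ have a lift to $T_0/T_r$, with boundary $\eta\in\pi_{2n-1}\mathrm{gr}^rT$.*

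*(a) The class $\xi^p$ lifts to $T_0/T_{pr}$.*

*Suppose further that $p=[C]$ in $\pi_0^CA$, and that $r=2n+2j$ for an integer $j\ge0$.*

*(b) The class $\xi^p$ lifts to $T_0/T_{pr+1}$.*

*(c) The class $\xi^{p-1}\eta$ has a lift to $T_r/T_{pr}$ whose boundary in $\mathrm{gr}^{pr}$ is $N(\tilde\eta)\beta^{pj+1}$, up to a factor in $\mathbb F_p^\times$.*

*Proof.* The lift is a map of filtered spectra $X\to T$, where $X_t=S^{2n-1}$ for $0<t\le r$ and $X_t=0$ otherwise. Let $Y=D_pX$ be its $p$-local extended power, which maps to $T$. Then $Y_0=0$, and the only possibly nonzero layers are
$$\mathrm{gr}^{ir}Y=D_{p-i}S^{2n}\otimes D_iS^{2n-1}\qquad(0\le i\le p).$$
These vanish for $2\le i\le p-1$, and $\mathrm{gr}^rY=S^{2pn-1}$. The bottom cell $\iota$ of $\mathrm{gr}^0Y$ maps to $\xi^p$, and the generator of $\mathrm{gr}^rY$ maps to $\xi^{p-1}\eta$. By the Leibniz rule, the boundary of $\iota$ is $p$ times that generator.

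(a) It follows that $\iota$ lifts to $\mathbb S/p\otimes Y_0/Y_{pr}$. Extend the unit to a map $\mathbb S/p\to T_0$ and multiply.

(b) Choose the map $\mathbb S/p\to T_0$ to be induced by an equivariant map $\mathbb S/(p-[C])\to\tau_{\ge0}A$. Its composite to $\mathrm{gr}^0T$ then factors through $(H\mathbb Z)^{tC}$.

The obstruction to lifting one step further is the image of a class of odd degree under
$$\mathbb S/p\otimes D_pS^{2n-1}\longrightarrow\mathrm{gr}^0T\otimes D_p\,\mathrm{gr}^rT\longrightarrow\mathrm{gr}^{pr}T.$$
The element $\tilde\eta$ defines a map $\mathbb L\to\pi_rA$, and $\eta$ factors through $(\Sigma^rH\mathbb L)^{tC}$. The multiplication $H\mathbb Z\otimes D_p(\Sigma^rH\mathbb L)\to\Sigma^{pr}H\pi_{pr}A$ factors equivariantly through the bottom homotopy group $\mathrm{Sym}^p\mathbb L$ of its source. So the displayed map factors through $(\Sigma^{pr}H\mathrm{Sym}^p\mathbb L)^{tC}$, and the obstruction vanishes by (3.2).

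(c) The spectrum $Y_r=\Sigma^{-1}D_pS^{2n}$ has $\pi_{2pn-2}=0$. Hence the boundary of the generator of $Y_r/Y_{pr}$ generates $\pi_{2pn-2}D_pS^{2n-1}=\mathbb Z/p$.

As in (b), its image in $\mathrm{gr}^{pr}T$ comes from a class $c\,\mathsf n\beta^{pj+1}\in\hat H^*(C;\mathrm{Sym}^p\mathbb L)$. To see that $c\ne0$, apply the augmentation $\mathbb L\to\mathbb F_p$. The class $\alpha\beta^{j+1}$ becomes $a\beta^j$, where $a$ generates $H^1(C;\mathbb F_p)$. By the construction of the Steenrod operations, the bottom class of the extended power evaluates to a nonzero multiple of the Bockstein of $P^j(a\beta^j)=a\beta^{pj}$. That Bockstein is nonzero. ∎

Apply this to $A=E'$, whose homotopy lies in degrees divisible by $2(p-1)=2e_1$. The class $b$ lifts to $T_0/T_{2e_1}$. Since $2pe_i+2(p-1)=2e_{i+1}$, part (b) and induction show that
$$b^{p^{i-1}}\text{ lifts to }T_0/T_{2e_i}\quad\text{for every }i\ge1.\tag{4.1}$$

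## 5. Proof of Theorem A

Let $G=\langle\gamma\rangle$ have order $p^n$, write $f=p^{n-1}m$, and let $G'$ be the subgroup of index $p$. Let $\lambda$ be any complex character of $G$ of order $p$. Bounds like the following appear in [DLS] and [OAI].

**Lemma 5.1.** *Put $\nu=p^n(p^m-1)+1$. Then $a_\lambda^{\nu}=0$ in $\pi_\star^GE$.*

*Proof.* Let $R=N_e^GMU$, a genuine commutative $G$-ring with $\Phi^GR=MU$ [HHR]. A complex orientation of $E$ and its conjugates give a $G$-map $R\to E$, multiplicative on underlying homotopy.

Put $e=p^m-1$. Let $t\in\pi_{2e}(MU\otimes MU)$ be the coefficient of $x^{e+1}$ in the series comparing the two orientations. Place it in the factors of $R$ indexed by $1$ and $\gamma$. The endomorphism $\gamma-1$ has height $m$, so $t$ maps to a unit in $E_*$. Hence $z=N_e^G(t)\in\pi^G_{2e\rho}R$ also maps to a unit.

The class $\Phi^Gz$ is the image of $t$ under multiplication $MU^{\otimes G}\to MU$, which is zero. So $a_{\bar\rho}^{2e}z$ lifts to $\pi_{2e}^G(S(\infty\lambda)_+\otimes R)$. Multiplying this lift by $a_\lambda^{e+1}$ lands in
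$$\pi_{2e}\big(S^{(e+1)\lambda}\otimes R^{G'}\big)_{hG/G'},$$
which is zero because $R^{G'}$ is connective. Thus $a_{\bar\rho}^{2e}a_\lambda^{e+1}=0$ in $E$.

Finally, $2\bar\rho$ is the sum of the nontrivial complex characters. Each has a power equal to $\lambda$, so its Euler class divides $a_\lambda$. ∎

**Proposition 5.2.** *The virtual representation $p^{f+n-1}(\lambda-2)$ is a period.*

*Proof.* Put $j=p^{f+n-1}$. Let $A=E'$ if $n=1$, and $A=E^{hG'}$ if $n\geq2$. Form $T$ using the action of $\bar C=G/G'$ on $A$.

We claim that $b^j$ lifts to $T_0/T_r$ for some $r\ge2\nu-1$.

* For $n=1$, (4.1) gives $r=2e_{f+1}>2pe_f+1$.
* For $n\ge2$, apply Lemmas 4.1 and 4.2(a) repeatedly, starting from $r=1$. This gives $r=p^{f+n-1}$. Since $f\ge3m\ge m+2$, we have $r\ge p^{n+m+1}>2\nu$.

Let $U=S^{j(\lambda-2)}$. Euler classes are invertible in Tate constructions, so the lift is a class in $\pi_0(U\otimes\tau_{[0,r)}A)^{t\bar C}$. The homotopy orbits are connective, so this class lifts to the homotopy fixed points. Its underlying class is an integer prime to $p$ plus a trace. It therefore maps to a unit in $E_0$.

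Restrict this class to the free $\bar C$-complex $S(\nu\lambda)$. Its dimension is $2\nu-1\le r$, so the class lifts there from $\tau_{[0,r)}A$ to $\tau_{\ge0}A$. We obtain an element of $\pi_0^G(U\otimes E^{S(\nu\lambda)})$ whose underlying class is a unit in $\pi_0E^{S^{2\nu-1}}=E_0$.

By Lemma 5.1, the map $E\to E^{S(\nu\lambda)}$ has an equivariant retraction. Applying it gives a unit in $\pi_0^G(U\otimes E)$. ∎

By induction on $n$, the integer $2j=2p^{f+n-1}$ is a period for $G'$. This is clear when $G'$ is trivial. Its induction to $G$ is $2j+j\sum\lambda$, summed over the $p-1$ characters of order $p$. Proposition 5.2 now shows that $2pj=2p^{f+n}$ is a period for $G$. With Lemma 2.1, this proves Theorem A. ∎

## 6. Proof of Theorems D and B(1)

Take $A=E'$ in §4. Choose lifts as in (4.1), and let $\eta_i\in\hat H^*(C;\pi_{2e_i}E')$ be their boundaries. These are permanent cycles. The main point is to show that they are independent.

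Let $\psi_f:E_*\to K_*$ be the reduction. For $i<f$, use Theorem C for the group $C$ to define $\psi_i:E_*\to K_*[\varepsilon]/\varepsilon^2$ by
$$g^jw_f\mapsto\bar w_f,\qquad g^jw_i\mapsto\varepsilon\bar w_f,\qquad g^jw_{i'}\mapsto0\quad(i'\ne i,f).$$
These maps are $C$-invariant. They are $\mu$-equivariant if $\varepsilon$ has weight $\chi^{-e_i}$. By Lemma 3.1, $\psi_i(gx-x)$ has order exactly $p^i$.

**Proposition 6.1.** *For $1\le i\le f$, we have $\psi_i(\eta_i)\ne0$.*

*Proof.* Put $e=e_i$ and $\ell=p^{i-1}$.

*Step 1: a quotient module.* Let $Z$ be the cofibre of the transfer $S^{-2}\to C_+\otimes S^{-2}$. This is a dual spoke sphere in the terminology of [HSW]. By (3.1), each $w_{i'}$ extends to a map $E\otimes Z\to E$. After twisting the source by a character, this map can be taken $\mu$-equivariant, because $|\mu|$ is prime to $p$.

Take the $(p-1)$-st symmetric power over $E$ of its cofibre. Since $(p-1)!$ is invertible, its cell filtration has layers $\Sigma^j\Lambda^j(E\otimes Z)$ for $0\le j\le p-1$. The natural nonequivariant map to it from $\bigotimes_{j=0}^{p-2}E/g^jw_{i'}$ is an equivalence on these layers. So it is an equivariant model for that Koszul quotient.

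Tensor these modules together for $i'\ne i,f$. If $i<f$, also take the cofibre of $N(w_i)$. The resulting module has homotopy $E_*/J$, where $J$ is generated by the regular sequence just killed. The map $\psi_i$ factors through $E_*/J$. The calculation of (3.3) gives
$$\hat H^*(C;E_*/J)=k[v^{\pm1},b^{\pm1}]\otimes\Lambda(\alpha_i,\alpha_f),$$
with a single exterior generator if $i=f$.

In internal degree $2t$, the only $\mu$-weights that can occur here, or in the target of $\psi_i$, are $\chi^t$ and $\chi^{t-e}$. Both are nontrivial for $0<t<e$. Let $M$ be the $\mu$-fixed points of our module. Then
$$\hat H^*(C;\pi_tM)=0\qquad(0<t<2e).\tag{6.1}$$

*Step 2: a differential on projective space.* Let $X=\mathbb{CP}^{e+1}$, with generator $c\in H^2(X;\mathbb Z)$. Consider the filtered spectrum $((\tau_{\ge\bullet}M)^{tC})^X$. By (6.1), its differential
$$\partial:\hat H^*(C;\pi_0M)[c]/c^{e+2}\longrightarrow\hat H^*(C;\pi_{2e}M)[c]/c^{e+2}$$
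is defined on all classes. We compute the coefficient $\kappa\in H^1(C;\pi_{2e}M)$ of $c^{e+1}$ in $\partial c$ in two ways.

Rescale $x$ by a unit to get a complex orientation $x'$ of $E'$. Its norm, divided by $a_{\bar\rho}^2$, is a class in $\pi_{-2}T_0^X$. Up to sign, its leading term is
$$z=-\beta^{1-p}\prod_{j\in\mathbb F_p}(c+j\beta)=c-b^{p-1}c^p.$$
So $\partial$ commutes with multiplication by $z$. Inverting this formula gives $c=\sum_j b^{p^j-1}z^{p^j}$, and hence $\partial c=\sum_j\partial(b^{p^j-1})z^{p^j}$. The coefficient of $c^{p\ell}=c^{e+1}$ is
$$\kappa=\partial(b^{p\ell-1})-b^{(p-1)\ell}\,\partial(b^{\ell-1})=-b^{(p-1)\ell-1}\eta_i.\tag{6.2}$$
The last equality is the Leibniz rule, using $d_{2e+1}(b^\ell)=\eta_i$.

*Step 3: the same coefficient from the formal group.* The obstructions to lifting $c$ to an equivariant class in $(\tau_{[0,2e)}M)^2(X)$ lie in odd group cohomology. They vanish by (6.1). Choose such a lift, and lift it further, nonequivariantly, to
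$$\tilde c=x'+m_1x'^2+\dots+m_ex'^{\,e+1},\qquad m_t\in\pi_{2t}M.$$
The $H^1$-component $\kappa$ of the next obstruction is, up to sign, the class of $g\tilde c-\tilde c$.

By the weight calculation in Step 1, $\psi_i(m_t)=0$ for $0<t<e$. Also $C$ acts trivially on the target of $\psi_i$. Thus $\psi_i(g\tilde c-\tilde c)=\psi_i(gx'-x')$, whose coefficient of $x'^{\,e+1}$ is nonzero. There are no nonzero $1$-coboundaries for a trivial action, so $\psi_i(\kappa)\ne0$. Now apply (6.2). ∎

**Proof of Theorem D.** In (3.3), work modulo the $\delta_j$ and products of the $\alpha_j$. By $\mu$-invariance, $\eta_i$ is then a multiple of $\alpha_i$. By Proposition 6.1, the multiple is nonzero. So the $\eta_i$ can replace the $\alpha_i$ as exterior generators.

The norm induces a Frobenius-semilinear isomorphism
$$E_*/(ga-a:a\in E_*)=k[[w_1/w_f,\dots,w_{f-1}/w_f]][w_f^{\pm1}]\longrightarrow k[[\delta]][N(w_f)^{\pm1}].$$
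For $a\in E_{2t}$, the class $N(a)\beta^{(p-1)t}$ is a permanent cycle, represented up to sign by $a_{\bar\rho}^{2t}N_e^C(a)$. So $k[[\delta]][v^{\pm1}]$ consists of permanent cycles.

Let $\theta_i$ be the boundary given by Lemma 4.2(c). It is a unit multiple of $N(\tilde\eta_i)\beta^{(p-1)e_i}$, where $\tilde\eta_i\in\pi_{2e_i}E'$. In the source of the norm isomorphism, $\mu$-invariance and Proposition 6.1 show that the leading term of $\tilde\eta_i$ is a nonzero multiple of $w_iw_f^{-p^i}$. This proves the assertions about the $\theta_i$.

Put $R_i=k[[\delta]][v^{\pm1}]/(\theta_1,\dots,\theta_{i-1})$. Suppose inductively that
$$\hat E_{2(p-1)e_{i-1}+2}=R_i[b^{\pm p^{i-1}}]\otimes\Lambda(\eta_i,\dots,\eta_f).$$
By (4.1), the next differential is $d_{2e_i+1}(b^{p^{i-1}})=\eta_i$. Its homology is
$$R_i[b^{\pm p^i}]\otimes\Lambda\big(\eta_ib^{(p-1)p^{i-1}},\eta_{i+1},\dots,\eta_f\big).$$
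The class $b^{p^i}$ survives to page $2e_{i+1}+1$, which is later than page $2(p-1)e_i+1$. So the next differential is the one in Lemma 4.2(c). Its target $\theta_i$ is a non-zero-divisor in $R_i$, and the induction continues. At $i=f$ the spectral sequence becomes zero. ∎

**Proof of Theorem B(1).** A unit in $\pi_tE^{hC}$ gives an invertible permanent cycle of bidegree $(0,t)$. On the last nonzero page it is a scalar multiple of $v^ab^{p^fj}$. Filtration zero forces $(p-1)a=p^fj$, so $p^f\mid a$. Hence $t=2pa$ is divisible by $2p^{f+1}$. Theorem A and Lemma 2.1 finish the proof. ∎

## 7. Proof of Theorem B(2)

Now let $p=2$, $G=C_{2^n}$, $h=2^{n-1}m$ and $C=C_2$. The case $n=1$ is in [HS], so assume $n\ge2$. In particular, $h$ is even.

For an $E$-module $X$, let $\Gamma X\to X\to LX$ be the cofibre sequence for local cohomology at $\mathfrak m$. Its boundary map is written $\partial$. We have $\pi_*\Gamma E=\Sigma^{-h}E_*/\mathfrak m^\infty$. In each even degree its socle, the submodule killed by $\mathfrak m$, is one-dimensional over $k$ and is contained in every nonzero submodule.

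### 7.1 Results used

**The group $C_2$.** Let $\sigma$ be the sign representation. Hahn and Shi [HS, Theorem 1.4] show that $1+\sigma$ is a period, with unit $\bar u$. They show that the differentials in the $RO(C)$-graded homotopy fixed point spectral sequence are generated by
$$d_{2^{i+1}-1}\big(u_{2\sigma}^{2^{i-1}}\big)=u_i\,\bar u^{\,2^i-1}a_\sigma^{2^{i+1}-1}\qquad(1\le i\le h).$$
Here $\mathfrak m=(u_0,\dots,u_{h-1})$, with $u_0=2$, and $u_h=1$.

Put $Q=E\otimes S^{2^h(\sigma-1)}$, so that $Q\simeq\Sigma^{-2^{h+1}}E\simeq Q^{-1}$. Their calculation gives the following facts.

1. The image of $\pi_0^CQ\to\pi_0Q=E_0$ is $\mathfrak m$.
2. There is a class $u\in\pi_0^C\,Q^{S((2^{h+1}-1)\sigma)}$ with underlying class $1$.
3. $\pi_{-1}^CQ=0$.
4. The $u_i$ lift to $\pi_0^CE$, and $u_i\,a_\sigma^{2^{i+1}-1}=0$ for $0\le i\le h$.

For (3) and (4), use $\bar u$ to make all degrees integral. A nonzero class on $E_\infty$ in positive filtration $s$, with $2^i-1\le s\le2^{i+1}-2$, then has $i\le h$ and stem congruent to $s$ modulo $2^{i+2}$. So there are no such classes in the stems $2^{j+1}-1$ with $1\le j\le h$, and only filtration $1$ occurs in stem $1$.

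By (4), $a_\sigma$ is nilpotent. Taking norms shows that $E^{tH}=0$ for all $H\subset G$. So homotopy orbits and homotopy fixed points agree for equivariant $E$-modules.

**Known periods.** By [D+, Theorem A and Proposition 2.5], $2^{h+n+1}$ is a period for $G$, and $2^{h+1}(1-\sigma_H)$ is a period for each nontrivial subgroup $H$. Norming up one subgroup at a time gives $N_C^GQ\simeq\Sigma^{-2^{h+n}}E$, where the norm is taken relative to $E$. It therefore suffices to prove that
$$N_C^GQ\not\simeq E.\tag{7.1}$$

**A connective model.** Take $k=\mathbb F_{2^m}$ and the form of $E$ in [BHSZ]. It has commuting actions of $G=\langle\gamma\rangle$ and $\Pi=\mathrm{Gal}(k/\mathbb F_2)\ltimes k^\times$. Let $B=BP^{((G))}\langle m\rangle$.

* The underlying homotopy $B_*$ is polynomial over $\mathbb Z_{(2)}$ on the $h$ classes $\gamma^jt_i$, with $1\le i\le m$ and $0\le j<2^{n-1}$. The equivariant quotient of $B$ by these generators is $H\underline{\mathbb Z}_{(2)}$. This is the Reduction Theorem of [HHR].
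* There is a class $\mathfrak d$ such that $\mathfrak d^{-1}B_*/(2,v_1,\dots,v_{h-1})=\mathbb F_2[t_m^{\pm1}]$ [BHSZ]. The kernel $\mathfrak p$ of the map from $B_*$ to this ring is generated by $2$, the $\gamma^jt_i$ with $i<m$, and the $\gamma^jt_m-t_m$.
* There is a $G$-map $\mathfrak d^{-1}B\to E^{h\Pi}$ that is a $K(h)$-equivalence [QZ, Corollary 3.6].

### 7.2 Duality

Let $I$ be the Brown–Comenetz dual of the sphere, with trivial action. The next proof combines local cohomology, as used for $C_2$ in [GM], with the argument for the Gap Theorem of [HHR].

**Proposition 7.1.** *There is a representation $V$ of dimension $h+2$, with $G$ acting freely on $S(V)$, and a $G$-map $\Gamma E\to S^{V-2}\otimes I$ whose induced functional $\phi:\pi_h\Gamma E\to\mathbb Q/\mathbb Z$ is nonzero on the socle.*

*Proof.* Write $\mathfrak p=(2,z_1,\dots,z_{h-1})$, and put $\mathfrak o=\mathfrak p+(t_m)$. There are $G$-maps
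$$\Gamma E\longrightarrow(\Gamma E)^{h\Pi}\simeq\mathfrak d^{-1}\Gamma_{\mathfrak p}B\longrightarrow\Sigma\Gamma_{\mathfrak o}B.$$
The first is multiplication by an element of $W(k)$ with $\Pi$-trace $1$, followed by the transfer. It is a retraction on homotopy groups. The last is the localization boundary. The socle element $1/(2z_1\cdots z_{h-1}t_m)$ maps to a nonzero element of the top homotopy group of $\Sigma\Gamma_{\mathfrak o}B$.

We now describe this target genuinely. The fibre of inverting $\bar t_i$ has an increasing filtration whose layers are copies of the quotient by $\bar t_i$, suspended by $-1-j(2^i-1)\rho_C$ for $j\geq1$. Norm these fibres from $C$ to $G$, tensor them with $B$, and take local cohomology at $2$.

Put $r=\sum_{i\le m}(2^i-1)$ and $\mathsf A=\mathbb Z/2^\infty$. The distributive law for norms [HHR, §2.4] and the Reduction Theorem give a genuine model for
$$Y=\Sigma^{m\rho_{G/C}+r\rho_G}\,\Sigma\Gamma_{\mathfrak o}B$$
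with an exhaustive increasing filtration. Its first term is $H\underline{\mathsf A}$. Its other layers are sums of spectra $G_+\wedge_HS^{-j\rho_H}\otimes H\underline{\mathsf A}$ with $j\ge1$.

Let $\lambda$ be a faithful complex character of $G$. On each of these other summands, $\pi^G_{\lambda-1}$ is
$$\tilde H^1(S^{\lambda+j\rho_H}/H;\mathsf A).$$
This vanishes because the orbit space is the suspension of a connected space. Hence
$$\pi_{\lambda-2}^GH\underline{\mathsf A}=\tilde H^2(S^\lambda/G;\mathsf A)=\mathsf A$$
injects into $\pi_{\lambda-2}^GY$. This copy of $\mathsf A$ is carried by the free top cell of $S^\lambda$. So the transfer from the underlying group $\pi_0Y=\mathsf A$ to $\pi_{\lambda-2}^GY$ is injective.

The transfer factors through $\pi_0(S^{2-\lambda}\otimes Y)_{hG}$. Since $\mathbb Q/\mathbb Z$ is injective, there is a Borel $G$-map $Y\to S^{\lambda-2}\otimes I$ that is injective on $\pi_0$.

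Compose the maps constructed, and multiply by a unit of $E$ in degree $(m+r)\rho_G$. This gives the result with $V=\lambda+m(\rho_G-\rho_{G/C})$. ∎

Put $S=S(V)$, a free sphere of dimension $h+1$. For $H\subset G$ and $\delta\in\pi_{j+h+1}X$, let $[\delta]_H\in\pi_j^HX^S$ be the class obtained by collapsing $S$ onto one $H$-orbit of top cells. It is the transfer of $[\delta]_e$.

**Corollary 7.2.**

*(a) If a class in $\pi_{-1}^H\Gamma E$ restricts on $S$ to $[\delta]_H$, then $\phi(c\delta)=0$ for all $c\in W(k)$.*

*(b) $\pi_{V-1}^C\Gamma Q=0$.*

*Proof.* (a) In the cofibre sequence $\Gamma E\to(\Gamma E)^S\to S^{1-V}\otimes\Gamma E$, the class $[\delta]_H$ maps to $\mathrm{tr}_e^H\delta$. So this transfer is zero. Since orbits and fixed points agree, $\delta$ is zero in $\pi_0(S^{2-V}\otimes\Gamma E)_{hH}$. This group is a $W(k)$-module, and $\phi$ factors through it.

(b) By Matlis duality, Proposition 7.1 identifies $E$ equivariantly with the Brown–Comenetz dual of $S^{2-V}\otimes\Gamma E$. So the Pontryagin dual of $\pi_{V-1}^C\Gamma Q$ is $\pi_{-1}^CQ^{-1}$, which is zero by (3). ∎

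### 7.3 The obstruction

*Step 1: $Q$ is trivial away from the closed point.* The module $LQ$ has a finite filtration with layers $\Gamma_{(u_0,\dots,u_{i-1})}Q[u_i^{-1}]$ for $0\le i<h$. By (4), it is killed by $a_\sigma^e$, where
$$e=\sum_{i=0}^{h-1}(2^{i+1}-1)=(2^{h+1}-1)-(h+1).$$

Restrict the class $u$ of (2) to $S((h+1)\sigma)$. The obstruction to this restriction coming from $\pi_0^CQ$ is $a_\sigma^e$ times the corresponding obstruction for $u$. It therefore vanishes in $LQ$. So some $s\in\pi_0^CLQ$ agrees with $u$ on $S((h+1)\sigma)$.

As a $C$-space, $S=S((h+2)\sigma)$ has just one more orbit of cells. Hence
$$s|_S=u\,(1+[z]_C)$$
for some $z\in\pi_{h+1}LE$. Put $\delta=\partial z\in\pi_h\Gamma E$. Then $(\partial s)|_S=u\,[\delta]_C$.

*Step 2: $\delta$ generates the socle.* Suppose $\delta=0$. Then $\partial s$ restricts to zero on $S$, so it comes from $\pi_{V-1}^C\Gamma Q=0$. Thus $s$ lifts to $\pi_0^CQ$, with underlying class $1$. This contradicts (1).

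Let $c\in\mathfrak m$. By (1), it lifts to some $\tilde c\in\pi_0^CQ^{-1}$. The class $\tilde c\,\partial s\in\pi_{-1}^C\Gamma E$ restricts to $[c\delta]_C$, so $\phi(c\delta)=0$ by Corollary 7.2(a). The submodule $\mathfrak m\delta$ therefore does not contain the socle, and so it is zero.

*Step 3: take the norm.* Consider the $\mathbb E_\infty$-ring $(LE)^S$ with its $G$-action. On units, the norm is the transfer for its spectrum of units. Transfers preserve top-cell classes, so $N_C^G(1+[z]_C)=1+[z]_G$. Therefore
$$N_C^G(s)|_S=N_C^G(u)\,(1+[z]_G),\qquad \big(\partial N_C^Gs\big)\big|_S=N_C^G(u)\,[\delta]_G.$$

Suppose $N_C^GQ\simeq E$. Then $\partial N_C^Gs$ is a class in $\pi_{-1}^G\Gamma E$ restricting to $[c\delta]_G$ for a unit $c\in E_0$. By Corollary 7.2(a), $\phi$ vanishes on $W(k)c\delta$. By Step 2 this is the whole socle, contradicting Proposition 7.1.

This proves (7.1). So $2^{h+n}$ is not a period, and $\mathrm{per}(C_{2^n})=2^{h+n+1}$. Lemma 2.1 completes the proof of Theorem B. ∎

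## References

[BC] P. Bhattacharya and H. Chatham, *On the EO-orientability of vector bundles*, arXiv:2003.03795.

[BHSZ] A. Beaudry, M. A. Hill, X. D. Shi and M. Zeng, *Models of Lubin–Tate spectra via Real bordism theory*, Adv. Math. 392 (2021), 108020.

[BR] E. Belmont and R. Ray, preprint on the $3$-primary Kervaire invariant problem, Conjecture 0.1, as quoted in [OAI].

[D+] Z. Duan, M. A. Hill, G. Li, Y. Liu, X. D. Shi, G. Wang and Z. Xu, *Periodicity and finite complexity in higher real K-theories*, arXiv:2512.01161.

[DLS] Z. Duan, G. Li and X. D. Shi, *Vanishing lines in chromatic homotopy theory*, Geom. Topol. 29 (2025), 903–930.

[GM] J. P. C. Greenlees and L. Meier, *Gorenstein duality for Real spectra*, arXiv:1607.02332.

[HHR] M. A. Hill, M. J. Hopkins and D. C. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016), 1–262.

[Hi] M. A. Hill, report on joint work with M. J. Hopkins and D. C. Ravenel, Oberwolfach Reports (2007).

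[HS] J. Hahn and X. D. Shi, *Real orientations of Lubin–Tate spectra*, Invent. Math. 221 (2020), 731–776.

[HSW] J. Hahn, A. Senger and D. Wilson, *Odd primary analogs of Real orientations*, arXiv:2009.12716.

[Na] L. S. Nave, *The Smith–Toda complex $V((p+1)/2)$ does not exist*, Ann. of Math. 171 (2010), 491–509.

[OAI] OpenAI, *The Kervaire invariant problem at the prime three*, preprint (2026), github.com/openai/math.

[QZ] R. Quinn and Q. Zhu, *Structured quotients in Real homotopy theory*, arXiv:2606.25898.

[Ra] D. C. Ravenel, *Hiking in the Alps: $C_p$-fixed points of Lubin–Tate spectra*, lecture, Northwestern University (2023).
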